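# Krylov, ABP and Krylov–Safonov estimates for Lévy-driven equations with measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Krylov's $L^p$ occupation estimate, in every dimension, for nondegenerate stochastic integrals against an arbitrary Lévy process of order $\alpha\in(0,2]$. No Brownian component is needed, and the Lévy measure may be singular. Weak existence for Lévy-driven SDEs with Borel coefficients follows. For symmetric jumps we construct solutions that form a strong Feller process. We also obtain an $L^p$ Aleksandrov–Bakelman–Pucci estimate, a weak Harnack inequality and a Hölder estimate for the full class of nondegenerate symmetric stable operators with measurable coefficients. Finally, we show that existence can fail when the order itself is only measurable.

## 1. Introduction

The theory of diffusions with measurable coefficients rests on Krylov's estimate [13]

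$$\mathbb E\int_0^1|f(t,X_t)|\,dt\le C\|f\|_{L^p([0,1]\times\mathbb R^d)}\tag{K}$$

and on its analytic counterpart, the Aleksandrov–Bakelman–Pucci (ABP) estimate. Kühn [15] showed that a martingale problem for a Lévy-type operator with discontinuous coefficients is solvable if suitable approximations satisfy a uniform estimate of this kind. The difficulty is to prove such an estimate for jump processes.

### Previous results

* **SDEs with a measurable jump coefficient.** Weak existence for $dX=b\,dt+\sigma\,dZ$ is known in dimension one: see Zanzotto [22] and Kurenok [16] for stable noise, and Kühn [15] for a class of noises with holomorphic exponent. It is also known in the presence of a uniformly elliptic Brownian part (Anulova–Pragarauskas [1]).
* **Integral ABP estimates.** Guillen and Schwab [10] proved one for kernels of the special form $y^TA(x)y\,|y|^{-d-2-\alpha}$, and asked which operators admit such estimates. Kitano [12] obtained a pure $L^p$ bound for kernels of that form. Jiang and Xu [11] recently showed that every such bound fails for general even kernels $K(x,y)\asymp|y|^{-d-\alpha}$. Their example uses different coefficients for different jump lengths. These results leave open general homogeneous kernels, and even the generator of $dX=\sigma(X_-)\,dZ$ with $Z$ isotropic stable.
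* **Hölder estimates.** The nonlocal Krylov–Safonov theory of Bass–Levin [4], Caffarelli–Silvestre [6] and Schwab–Silvestre [19] needs an absolutely continuous part in the jump measure. The case of singular measures is listed as an open problem in [18]. Bass and Chen [3] treated cylindrical stable noise with a continuous matrix $\sigma$.

### Setting

Fix $\alpha\in(0,2]$ and $\lambda,\Lambda>0$. Let $Z$ be a Lévy process in $\mathbb R^n$ with triplet $(b_0,G,\nu)$ and $\mathbb Ee^{i\zeta\cdot Z_t}=e^{-t\psi(\zeta)}$. Assume

$$|\psi(\zeta)|\le\Lambda(1+|\zeta|^\alpha).\tag{1.1}$$

For $\sigma\in\Sigma:=[-1,1]^{d\times n}$, let $L_\sigma$ be the generator of $\sigma Z$. Its symbol is $q_\sigma(\xi)=\psi(\sigma^T\xi)$. For a probability measure $a$ on $\Sigma$, put $L_a=\int L_\sigma\,a(d\sigma)$ and $q_a=\int q_\sigma\,a(d\sigma)$. The *elliptic coefficients* form the compact convex set

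$$\mathcal A=\{a:\ \operatorname{Re}q_a(\xi)\ge\lambda|\xi|^\alpha-\Lambda\ \text{ for all }\xi\in\mathbb R^d\},$$

which we assume is nonempty.

An adapted càdlàg process $X$ in $\mathbb R^d$ is *admissible* if, for some progressively measurable $\mathcal A$-valued process $(a_t)$,

$$\varphi(X_t)-\int_0^tL_{a_s}\varphi(X_s)\,ds$$

is a martingale for all $\varphi\in C_c^\infty$, or equivalently for all $\varphi\in C_b^2$. Filtrations satisfy the usual conditions. A constant is *structural* if it depends only on $d,n,\alpha,\lambda,\Lambda$. We write $B_r$ for Euclidean balls centred at $0$, and $\tau_O$ for the exit time from an open set $O$.

There are two main examples. The choice $a_t=\delta_{\sigma_t}$ gives the stochastic integrals $X_0+\int_0^t\sigma_s\,dZ_s$. The second example consists of all symmetric stable operators

$$Lu(x)=\int_{S^{d-1}}\int_0^\infty\frac{u(x+r\theta)+u(x-r\theta)-2u(x)}{r^{1+\alpha}}\,dr\,\mu_x(d\theta),\tag{1.2}$$

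where $\alpha<2$, $\mu_x(S^{d-1})\le\Lambda_0$ and $\inf_{|e|=1}\int|e\cdot\theta|^\alpha\mu_x(d\theta)\ge\lambda_0>0$. To obtain them, take $n=1$ and $\nu(dr)=\Lambda_0|r|^{-1-\alpha}dr$, and let $a$ be $\mu_x/\Lambda_0$ with the remaining mass placed at $0$.

### Results

**Theorem 1 (Krylov estimate).** *There are structural $p\in(1,\infty)$ and $C$ such that (K) holds for every admissible process.*

**Theorem 2 (existence).** *For every Borel map $a:[0,\infty)\times\mathbb R^d\to\mathcal A$ and every initial law, the martingale problem for $L_{a(t,x)}$ has a solution.*

*In particular, let $Z$ be a Lévy process in $\mathbb R^d$ satisfying (1.1) and $\operatorname{Re}\psi(\zeta)\ge\lambda|\zeta|^\alpha-\Lambda$. Let $b,\sigma,\sigma^{-1}$ be bounded and Borel, with $b=0$ if $\alpha<1$. Then*

$$dX_t=b(t,X_{t-})\,dt+\sigma(t,X_{t-})\,dZ_t$$

*has a weak solution for every initial law. Every weak solution satisfies (K), with $p$ and $C$ depending also on the bounds for the coefficients.*

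**Theorem 3 (Krylov–Safonov estimate).** *Let $\alpha<2$ and let $\nu$ be symmetric. The following hold with positive structural constants.*

*(a) If $X$ is admissible, $|X_0|\le1$, and $\Gamma\subset[1,3]\times B_1$ is Borel, then*

$$\mathbb E\int_0^{\tau_{B_4}}1_\Gamma(t,X_t)\,dt\ge c|\Gamma|^{N_0}.$$

*(b) For every Borel map $a:\mathbb R^d\to\mathcal A$, the martingale problem for $L_{a(x)}$ is solved by a strong Markov family whose semigroup satisfies*

$$|P_tg(x)-P_tg(y)|\le C\|g\|_\infty\big(t^{-1/\alpha}|x-y|\big)^\beta$$

*for all bounded Borel $g$ and $0<t\le1$.*

Let $\mathcal M^+=\sup_{a\in\mathcal A}L_a$ and $\mathcal M^-=\inf_{a\in\mathcal A}L_a$. For $u\in C_b(\mathbb R^d)$ we read "$\mathcal M^+u\ge-f$ in $O$" in the viscosity sense: $\mathcal M^+\varphi(x)\ge-f(x)$ whenever $\varphi\in C_b^2$ and $u-\varphi$ has a global maximum at $x\in O$. The inequality $\mathcal M^-u\le f$ means $\mathcal M^+(-u)\ge-f$.

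**Theorem 4 (ABP, weak Harnack and Hölder estimates).** *Let $\alpha<2$ and let $\nu$ be symmetric. Let $u\in C_b(\mathbb R^d)$, let $f\ge0$ be continuous, and let $p$ be as in Theorem 1.*

*(a) If $O$ is bounded and open, $\mathcal M^+u\ge-f$ in $O$, and $u\le0$ outside $O$, then*

$$\sup u\le C\|f\|_{L^p(O)}.$$

*(b) If $u\ge0$ in $\mathbb R^d$ and $\mathcal M^-u\le f$ in $B_5$, then*

$$\|u\|_{L^{\epsilon_0}(B_1)}\le C\big(\inf_{B_1}u+\|f\|_{L^p(B_5)}\big).$$

*(c) If $\mathcal M^+u\ge-f$ and $\mathcal M^-u\le f$ in $B_5$, then*

$$\|u\|_{C^\beta(B_1)}\le C\big(\|u\|_\infty+\|f\|_{L^p(B_5)}\big).$$

*The constants are positive and structural, except that $C$ in (a) also depends on $\operatorname{diam}O$.*

Theorem 4 covers the whole class (1.2), with arbitrary spectral measures and no continuity in $x$. It therefore answers the ABP question of [10] and the Hölder question of [18] affirmatively for symmetric stable operators. The full Harnack inequality fails in this class [3].

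By [11], one cannot in general let the coefficient depend on the jump length. Nor can one let the order be measurable:

**Theorem 5.** *Let $0<\alpha_1<\alpha_2\le2$. There is an open set $A\subset\mathbb R^d$ with the following property. If $\alpha(x)=\alpha_1$ on $A$ and $\alpha(x)=\alpha_2$ off $A$, then the martingale problem with symbol $|\xi|^{\alpha(x)}$ has no solution, for any initial law.*

The exponent $p$ is not explicit, so for the kernels of [10] the range in [12] is more precise. We make no claim about uniqueness, or about uniformity of the constants as $\alpha\to2$.

### Method

Average the coefficient $a_t$ over space-time boxes with respect to the occupation measure. As the boxes shrink, these averages form a bounded martingale, so they barely change across most ranges of scales. Across such a range, a weak $(1,1)$ inequality prevents the occupation measure from concentrating.

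The use of a weak $(1,1)$ bound against concentration is inspired by De Philippis and Rindler [7]; see [2] for perturbative quantitative versions. Passing from square-summable oscillation to an $A_\infty$-type bound is in the spirit of Fefferman, Kenig and Pipher [9]. Section 7 adapts the covering argument of Krylov and Safonov [14].

## 2. Preliminaries

Constants $c,C$ are structural unless stated otherwise. The following consequences of (1.1) are standard [5]:

$$|b_0|+|G|\le C,\qquad\int\Big(1\wedge\frac{|y|^2}{r^2}\Big)\nu(dy)\le Cr^{-\alpha}\quad(0<r\le1),\qquad G=0\ \text{ if }\alpha<2.\tag{2.1}$$

The middle bound follows by averaging $\operatorname{Re}\psi$ over $|\zeta|\le1/r$. In particular, $\|L_\sigma\varphi\|_\infty\le C\|\varphi\|_{C^2}$.

**Rescaling.** Suppose $0<h^\alpha\le\ell\le\min(1,4h^\alpha)$. Then $\tilde\psi=\ell\psi(\cdot/h)$ satisfies (1.1) with $4\Lambda$, and every $a\in\mathcal A$ remains elliptic for $\tilde\psi$. If $X$ is admissible and $H\in\mathcal F_s$ has positive probability, then $(X_{s+\ell t}-x_0)/h$ is admissible for $\tilde\psi$ under $\mathbb P(\cdot\mid H)$.

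**Maximal inequality.** For admissible $X$ and a bounded stopping time $S$,

$$\mathbb P\Big(\sup_{s\le t}|X_{S+s}-X_S|\ge\rho\Big)\le Ct\sup_{|\zeta|\le1/\rho}|\psi(\zeta)|.\tag{2.2}$$

This is Dynkin's formula for a bump function of width $\rho$, as in [5, Theorem 5.1] and [15]. The right side is at most $Ct\rho^{-\alpha}$ for $\rho\le1$, and it tends to $0$ as $\rho\to\infty$. By Aldous' criterion, the admissible laws with a given initial law are tight. Their limits have no fixed times of discontinuity.

**Geometry.** For $z=(t,x)\in\mathbb R^{1+d}$ put

$$\|z\|=\max\big(|t|^{1/2},|x|_\infty^{\alpha/2}\big),\qquad D=2+2d/\alpha.$$

Then $\|z-z'\|$ is a metric. A ball $\mathbf B$ of radius $r$ in this metric has volume $2^{d+1}r^D$. We write $R\mathbf B$ for the concentric ball of radius $Rr$.

**Sums in weak $L^1$** (Stein–Weiss [21]). If $|\{|v_i|>s\}|\le c_i/s$ for all $s>0$ and $1\le i\le N$, then

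$$\Big|\Big\{\sum_i|v_i|>s\Big\}\Big|\le\frac{C(1+\log N)}{s}\sum_ic_i.\tag{2.3}$$

Indeed, discard the set where some $|v_i|>s$. The parts with $|v_i|\le s/(2N)$ sum to at most $s/2$. The remaining part of $v_i$ has $L^1$ norm at most $c_i(1+\log2N)$.

## 3. Constant coefficients

In this section $\nu$ is supported in the closed unit ball, and $a\in\mathcal A$ is fixed. Choose a smooth $\kappa:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $g\in C_c^\infty(\mathbb R^{1+d})$ define

$$Ug(t,\cdot)=\int_0^\infty\kappa(s)\,e^{sL_a}g(t+s,\cdot)\,ds.$$

Let $T_\sigma$ be the transpose of $L_\sigma U$. Write $\|\varphi\|_*=\sup_t\|\varphi(t,\cdot)\|_{C^{0,\alpha/2}}$.

**Lemma 6.** *There is a structural $\gamma>0$ such that:*

*(a) $\|Ug\|_*\le C\|g\|_{L^{D+1}}$.*

*(b) The $L^2\to L^2$ and $L^1\to L^{1,\infty}$ norms of $T_\sigma$ are at most $C$. Those of $T_\sigma-T_{\sigma'}$ are at most $C|\sigma-\sigma'|^\gamma$.*

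*(c) If $v\in L^2$ is supported in a ball $\mathbf B$ and has integral zero, then for $R\ge2$,*

$$\|T_\sigma v\|_{L^1((R\mathbf B)^c)}\le CR^{-\gamma}\|v\|_1.$$

*Proof.* The Lévy–Khintchine formula and the Cauchy–Schwarz inequality give

$$|\psi(\zeta+\zeta')-\psi(\zeta)|\le|\psi(\zeta')|+2|\psi(\zeta)\psi(\zeta')|^{1/2}.$$

Since the jumps are bounded, $|\psi(\zeta')|\le C(|\zeta'|^{\alpha\wedge1}+|\zeta'|^\alpha)$. Hence, with $\gamma_0=(\alpha\wedge1)/2$,

$$|q_\sigma(\xi)-q_{\sigma'}(\xi)|\le C|\sigma-\sigma'|^{\gamma_0}(1+|\xi|^\alpha).\tag{3.1}$$

The Fourier multiplier of $L_\sigma U$ is $-q_\sigma(\xi)\int_0^\infty\kappa(t)e^{it\omega-tq_a(\xi)}dt$. By ellipticity, the integral is bounded by $C(1+|\xi|^\alpha)^{-1}$. This proves the $L^2$ bounds.

Put $\phi(t)=\kappa(t)-\kappa(4t)$, which is supported in $[1/4,2]$. For $j\ge0$ put $\psi_j=4^{-j}\psi(4^{j/\alpha}\cdot)$, and let $q_\sigma^j,q_a^j$ be the corresponding symbols. They satisfy (1.1), ellipticity and (3.1) uniformly in $j$. The operator $T_\sigma$ is convolution with

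$$\sum_{j\ge0}2^{jD}K_j^\sigma(4^jt,4^{j/\alpha}x),\qquad K_j^\sigma(t,x)=-\frac{\phi(t)}{(2\pi)^d}\int e^{-ix\cdot\xi}q_\sigma^j(\xi)e^{-tq_a^j(\xi)}d\xi.$$

The partial sums converge strongly on $L^2$, because their multipliers converge boundedly. Directly from the formula,

$$|K_j^\sigma|+|\nabla_{t,x}K_j^\sigma|\le C,\qquad|K_j^\sigma-K_j^{\sigma'}|\le C|\sigma-\sigma'|^{\gamma_0}.\tag{3.2}$$

We claim also that

$$\int(1+\|z\|)\,|K_j^\sigma(z)|\,dz\le C.\tag{3.3}$$

Split $q^j=q'+q''$, where $q''$ comes from the jumps of $\psi_j$ of size greater than $1$. By (2.1), each derivative of $q'$ is $O(1+|\xi|^2)$, uniformly in $j$. Moreover, $\operatorname{Re}q_a'\ge\lambda|\xi|^\alpha-C$. So $e^{-tq_a'}$ and $q_\sigma'e^{-tq_a'}$ are bounded in the Schwartz class for $t\in[1/4,2]$.

The Lévy measure of $\psi_j$ gives mass at most $CR^{-\alpha}$ to $\{|y|>R\}$, for every $R\ge1$. Hence $q_\sigma''$ and $q_a''$ are Fourier transforms of measures that are bounded in the norm $\int(1+|x|)^{\alpha/2}d|\mu|$. This is a Banach algebra norm for convolution, so the same holds for $e^{-tq_a''}$. Multiplying the factors proves (3.3).

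The same factorization shows that the kernel with symbol $e^{-tq_a^j}$ and its gradient are bounded in $L^1\cap L^\infty$. Scaling and interpolation give, for $0<s\le2$,

$$\|e^{sL_a}g\|_{C^{0,\alpha/2}}\le Cs^{-1/2-d/(\alpha r)}\|g\|_{L^r(\mathbb R^d)}.$$

This power of $s$ belongs to $L^{r'}(0,2)$ when $r>D$. Taking $r=D+1$ proves (a).

Now let $(H_j,e)$ be either $(K_j^\sigma,1)$ or $(K_j^\sigma-K_j^{\sigma'},|\sigma-\sigma'|)$. If $|F|\le\epsilon\le C$ and $\int(1+\|z\|)|F|\le C$, then splitting at $\|z\|=\epsilon^{-1/(D+1)}$ gives

$$\int(1+\|z\|)^{1/2}|F|\le C\epsilon^{1/(2D+2)}.$$

Apply this to $H_j$, and to $H_j(\cdot-w)-H_j$ for $\|w\|\le1$. By (3.2), the latter function is bounded by $C(e^{\gamma_0}\|w\|)^{1/2}$. For a small structural $\gamma\le\min(\gamma_0,1/4)$ we obtain

$$\int(1+\|z\|)^{2\gamma}|H_j|\le Ce^\gamma,\qquad\int|H_j(z-w)-H_j(z)|\,dz\le Ce^\gamma\|w\|^{2\gamma}.$$

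For $\|w\|>1$, the second bound follows from the first. Therefore the full kernel $H$ satisfies, for $\|w\|\le r$ and $R\ge2$,

$$\int_{\|z\|\ge Rr}|H(z-w)-H(z)|\,dz\le Ce^\gamma\sum_j\min\big\{(2^jr)^{2\gamma},(2^jrR)^{-2\gamma}\big\}\le Ce^\gamma R^{-\gamma}.$$

This gives (c). For $R=2$ it is Hörmander's condition. Together with the $L^2$ bounds, it yields the weak $(1,1)$ bounds by the Calderón–Zygmund theorem [20, Chapter I, §5]. ∎

## 4. Concentration forces the coefficient to oscillate

Let $O\subset\mathbb R^{1+d}$ be open. A *supersolution in $O$* is a finite measure $M(dz,d\sigma)$ on $O\times\Sigma$, with first marginal $m$, such that:

* **(S1)** $\int(\partial_t+L_\sigma)\varphi\,dM\le0$ for all $0\le\varphi\in C_c^\infty(O)$.
* **(S2)** $a_F:=M(F\times\cdot)/m(F)$ belongs to $\mathcal A$ whenever $m(F)>0$.
* **(S3)** $M\le dz\otimes\pi$ for some finite measure $\pi$ on $\Sigma$.

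No constant will depend on $\pi$. The restriction of a supersolution to a smaller open set is again a supersolution, because $(\partial_t+L_\sigma)\varphi\ge0$ off the support of a nonnegative $\varphi$.

For a finite Borel partition $\mathcal S$ of $\Sigma$, write $|a|_{\mathcal S}^2=\sum_{S\in\mathcal S}a(S)^2$. Let $Q_0=(0,1)^{1+d}$.

**Lemma 7.** *Let $\chi\in C_c^\infty(Q_0)$ with $0\le\chi\le1$, and let $\eta>0$. There are $\varepsilon\in(0,1)$ and a finite partition $\mathcal S$, depending only on $\chi$, $\eta$ and the structural data, with the following property.*

*Let $M$ be a supersolution in $Q_0$. Let $F\subset Q_0$ be a countable disjoint union of Borel sets $F_i\subset\mathbf B_i$, where the balls $\mathbf B_i$ satisfy $\sum_i|\mathbf B_i|\le\varepsilon$. Then*

$$\int\chi\,dm\le\eta\,m(Q_0)+\varepsilon^{-1}\Delta,\qquad\Delta:=m(Q_0\setminus F)+\sum_im(F_i)\,|a_{F_i}-a_F|_{\mathcal S}^2.$$

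*Terms with $m(F_i)=0$ are omitted.*

*Proof.* Here constants may depend on $\chi$. Normalize $m(Q_0)=1$ and discard the $F_i$ of mass zero. We may assume $\Delta\le\varepsilon$, since otherwise the claim is trivial. Then $m(F)>0$, and we set $a=a_F$.

Let $m_S$ be the density of $M(\cdot\times S)$, and put $f=\chi m_\Sigma$. We shall prove $\int f\le\eta$.

*Step 1: localization.* For $\varphi\in C_b^\infty(\mathbb R^{1+d})$ put

$$\Phi(\varphi)=-\int\chi\,(\partial_t+L_\sigma)\varphi\,dM.$$

Applying (S1) to $\chi(\|\varphi\|_\infty\pm\varphi)$ gives

$$\Big|\int(\partial_t+L_\sigma)(\chi\varphi)\,dM\Big|\le C\|\varphi\|_\infty.$$

Also, $L_\sigma(\chi\varphi)-\chi L_\sigma\varphi-\varphi L_\sigma\chi$ equals

$$\nabla\chi\cdot\sigma G\sigma^T\nabla\varphi+\int\big(\chi(x+\sigma y)-\chi(x)\big)\big(\varphi(x+\sigma y)-\varphi(x)\big)\,\nu(dy).$$

This is bounded by $C\|\varphi\|_*$, because (2.1) gives $\int_{|y|\le1}|y|^{1+\alpha/2}\nu(dy)\le C$, and $G=0$ unless $\alpha=2$. Hence

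$$|\Phi(\varphi)|\le C\|\varphi\|_*.\tag{4.1}$$

We shall not use (S1) again. Deleting the jumps of $Z$ larger than $1$ changes $\Phi(\varphi)$ by at most $C\|\varphi\|_\infty$, and changes the symbols by bounded functions. After enlarging $\Lambda$, we may therefore assume that Section 3 applies and that (4.1) still holds.

Let $\mathbb S=(0,1)\times\mathbb R^d$. By (4.1), Lemma 6(a) and duality, there is $f_1$ with $\|f_1\|_{L^{1+1/D}(\mathbb S)}\le C$ such that $\Phi(Ug)=\int f_1g$ for all $g\in C_c^\infty(\mathbb S)$. For such $g$ we have $-(\partial_t+L_a)Ug=g$ on $\mathbb S$. Thus

$$\int(f-f_1)\,g=\int\chi\,(L_\sigma-L_a)Ug\,dM.\tag{4.2}$$

*Step 2: reduction to smallness in measure.* Take $g=g_1(t)g_2(x/R)$, with fixed cutoffs $0\le g_1,g_2\le1$ such that $g=1$ on $\operatorname{supp}\chi$ for all $R\ge1$. The first and second spatial derivatives of $Ug$ are $O(1/R)$. As the jumps are bounded, the right side of (4.2) is $O(1/R)$.

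Fix $R$ large and let $V=\operatorname{supp}g$. For every $\theta>0$, Hölder's inequality gives

$$\int f\le\frac\eta2+\int_V|f_1|\le\frac\eta2+3\theta|V|+C\,|\{|f_1|>3\theta\}|^{1/(D+1)}.$$

Here and below, level sets are taken in $\mathbb S$. We can therefore fix $\theta>0$, independent of $M$, such that it suffices to prove

$$|\{|f_1|>3\theta\}|\le3\theta.\tag{4.3}$$

*Step 3: discretizing the coefficient.* Let $\mathcal S_k$ be the nested dyadic partitions of $\Sigma$ into $2^{kdn}$ cubes $S$, with centres $\sigma_S$. Define

$$u_S=\chi\big(m_S-a(S)m_\Sigma\big),\qquad w_k=\sum_{S\in\mathcal S_k}T_{\sigma_S}u_S.$$

For every $k$ we have $\sum_{S\in\mathcal S_k}\|u_S\|_1\le2$. By (S3), also $\sum_{S\in\mathcal S_k}\|u_S\|_2\le2\pi(\Sigma)$. If $\hat S$ denotes the parent of $S$, then

$$w_{k+1}-w_k=\sum_{S\in\mathcal S_{k+1}}\big(T_{\sigma_S}-T_{\sigma_{\hat S}}\big)u_S.$$

By Lemma 6(b), $w_k$ converges in $L^2$. The map $\sigma\mapsto L_\sigma Ug$ is continuous in the supremum norm, so $\int w_kg$ tends to the right side of (4.2). Hence $w_k\to f-f_1$ in $L^2(\mathbb S)$.

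Lemma 6(b) and (2.3) give a bound that does not involve $\pi$:

$$\big|\{|w_{k+1}-w_k|>2^{-\gamma k/2}\}\big|\le C(k+1)2^{-\gamma k/2}.$$

Summing the tail, we can fix $k$, independent of $M$, such that

$$|\{|f-f_1-w_k|>\theta\}|\le\theta.\tag{4.4}$$

Set $\mathcal S=\mathcal S_k$. It remains to choose $\varepsilon$.

*Step 4: $w_k$ and $f$ are small in measure.* Each $\mathbf B_i$ has radius at most $\varepsilon^{1/D}$. So $\chi$ oscillates by at most $C\varepsilon^{1/D}$ on $\mathbf B_i$, and for $S\in\mathcal S$,

$$\Big|\int_{F_i}u_S\Big|\le m(F_i)\big(|a_{F_i}(S)-a(S)|+C\varepsilon^{1/D}\big).$$

Let $v_S$ be obtained from $u_S$ by replacing it on each $F_i$ by its Lebesgue average over $F_i$. The last inequality, the Cauchy–Schwarz inequality and $\Delta\le\varepsilon$ give

$$\|v_S\|_1\le2\varepsilon+\varepsilon^{1/2}+C\varepsilon^{1/D}\le C\varepsilon^{1/D}.$$

The functions $(u_S-v_S)1_{F_i}$ have integral zero and are supported in $\mathbf B_i$. They sum to $u_S-v_S$ in $L^2$, and their $L^1$ norms sum to at most $4$.

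Apply Lemma 6(b) to $v_S$, and Lemma 6(c) to these pieces with $R=\varepsilon^{-1/(2D)}$. Since $|\bigcup_iR\mathbf B_i|\le\varepsilon^{1/2}$, we get

$$|\{|w_k|>\theta\}|\le\varepsilon^{1/2}+C_k\theta^{-1}\big(\varepsilon^{1/D}+\varepsilon^{\gamma/(2D)}\big).$$

Finally,

$$|\{f>\theta\}|\le|F|+\theta^{-1}m(Q_0\setminus F)\le\varepsilon+\varepsilon/\theta.$$

For small $\varepsilon$, both right sides are at most $\theta$. With (4.4), this proves (4.3). ∎

## 5. Proof of Theorem 1

### The occupation measure

Define a measure $M^0$ by

$$\int\Psi\,dM^0=\mathbb E\int_0^{12}\int_\Sigma\Psi(t,X_t,\sigma)\,a_t(d\sigma)\,dt.$$

For $0\le\varphi\in C_c^\infty(\{t<12\})$, Dynkin's formula gives

$$\int(\partial_t+L_\sigma)\varphi\,dM^0=-\mathbb E\varphi(0,X_0)\le0.$$

Let $M$ be the convolution of $M^0$, in the variable $z$, with a smooth compactly supported probability density on $\{|t|<1\}$. Then $M$ has mass $12$ and is a supersolution in $\{t<11\}$. Property (S2) holds because $\mathcal A$ is closed and convex.

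We shall find a structural $\vartheta\in(0,1)$ such that

$$m(E)\le C|E|^\vartheta\qquad\text{for all open }E\subset(-1,2)\times\mathbb R^d.\tag{5.1}$$

This suffices. Letting the mollifier shrink gives (5.1) for the marginal of $M^0$, and outer regularity extends it to Borel sets. If $p>1/\vartheta$ and $\|f\|_p=1$, the left side of (K) is then at most

$$\int_0^\infty\min(1,Cs^{-p\vartheta})\,ds<\infty.$$

### Shifted grids and Whitney boxes

For $j\ge0$ put $\ell_j=4^{-j}$ and $h_j=2^{-\lceil2j/\alpha\rceil}$. Then $h_j^\alpha\le\ell_j\le4h_j^\alpha$. The boxes of generation $j$ are the tiles of the lattice tiling by $[0,\ell_j)\times[0,h_j)^d$. These tilings are nested. Each box has diameter at most $2^{-j}$ and volume comparable to $2^{-jD}$.

We use a version of the one-third trick. Fix an odd $N\ge d+2$. For $s=0,\dots,N-1$, let grid $s$ be this system of boxes translated by $(s/N)(1,\dots,1)$.

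Let $\Omega$ be open with $|\Omega|\le1$. Then $\operatorname{dist}(z,\Omega^c)<1$ for all $z$. Call a box of generation $j$ *deep* if $\operatorname{dist}(\cdot,\Omega^c)\ge2^{1-j}$ on it. The maximal deep boxes of grid $s$ form a partition $\mathcal W^s(\Omega)$ of $\Omega$. Each of them has a parent that is not deep. So on a box of $\mathcal W^s(\Omega)$ of generation $j$,

$$2\le2^j\operatorname{dist}(\cdot,\Omega^c)<6.\tag{5.2}$$

If $\Omega\subset\Omega'$, every box of $\mathcal W^s(\Omega)$ lies in a box of $\mathcal W^s(\Omega')$.

Put $c_0=2^{-2-2/\alpha}/N$. The *core* $Q^\circ$ of a box $Q$ is the image of $[c_0,1-c_0]^{1+d}$ under the natural affine map from the unit cube onto $Q$. We claim that

$$\Omega=\bigcup_s\ \bigcup_{Q\in\mathcal W^s(\Omega)}Q^\circ.\tag{5.3}$$

Fix $z\in\Omega$. By (5.2), there is $j$ such that the $N$ Whitney boxes containing $z$ all have generation $j-1$ or $j$.

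Consider one coordinate, and let $2^{-l}$ be the side length of generation $j$ in that coordinate. Since $N$ is odd, the generation-$j$ walls of different grids are at least $2^{-l}/N$ apart. So at most one grid has such a wall at distance less than $2^{-l}/(2N)$ from $z$ in this coordinate.

There are $d+1<N$ coordinates, so some grid has no such wall in any coordinate. Side lengths of consecutive generations differ by a factor of at most $2^{1+2/\alpha}$. Hence $z$ lies in the core of its Whitney box in that grid, which proves (5.3).

Fix $\chi$ equal to $1$ on $[c_0,1-c_0]^{1+d}$. Take $\varepsilon$ and $\mathcal S$ from Lemma 7, with $\eta=1/(2N)$ and with $4\Lambda$ in place of $\Lambda$.

### Enlarging the set

We may assume $0<|E|\le1$. Let $\delta\in(0,1)$ be a small structural number, fixed below. Put $\Omega_0=E$. Let $\Omega_i$ be the union of all open balls $\mathbf B$ with

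$$|\mathbf B\cap\Omega_{i-1}|>\delta|\mathbf B|.$$

Then $\Omega_{i-1}\subset\Omega_i$. By Vitali's lemma, $|\Omega_i|\le A|\Omega_{i-1}|$, where $A=3^D/\delta$.

Let $I$ be the largest integer with $A^I|E|\le1$. For $i\le I$, the balls forming $\Omega_i$ have radius at most $3^{i-I}$. So $\Omega_I$ lies within distance $3$ of $E$, and hence in $\{t<11\}$.

Let $1\le i\le I$, and let $Q\in\mathcal W^s(\Omega_i)$ have generation $j$. By (5.2), some ball of radius $7\cdot2^{-j}$ contains $Q$ and meets $\Omega_i^c$. Therefore

$$|Q\cap\Omega_{i-1}|\le C\delta|Q|.$$

Rescale $Q$ to the unit cube. The restriction of $M$ to the interior of $Q$ becomes a supersolution for $\ell_j\psi(\cdot/h_j)$. Each box $P\in\mathcal W^s(\Omega_{i-1})$ inside $Q$ is mapped into a ball of volume at most $C|P|/|Q|$. These volumes sum to at most $C\delta$.

Fix $\delta$ so that $C\delta\le\varepsilon$. Boundaries of boxes are $m$-null, so Lemma 7 applied to the sets $P\cap E$ gives

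$$m(Q^\circ)\le\frac{m(Q)}{2N}+\frac1\varepsilon\Big(m(Q\setminus E)+\sum_{P\subset Q}m(P\cap E)\,|a_{P\cap E}-a_{Q\cap E}|_{\mathcal S}^2\Big).\tag{5.4}$$

### The martingale argument

Define

$$e_i^s=\sum_{Q\in\mathcal W^s(\Omega_i)}m(Q\cap E)\,|a_{Q\cap E}|_{\mathcal S}^2\in[0,m(E)].$$

The measure $a_{Q\cap E}$ is the mean of the $a_{P\cap E}$ with weights $m(P\cap E)$. So the last sum in (5.4), summed over $Q$, equals $e_{i-1}^s-e_i^s$.

Sum (5.4) over $Q$ and $s$, use (5.3), and absorb the term $\frac12m(\Omega_i)$. This gives

$$\frac12m(E)\le\frac12m(\Omega_i)\le\frac1\varepsilon\Big(N\,m(\Omega_i\setminus E)+\sum_s(e_{i-1}^s-e_i^s)\Big).$$

Let $J=\lceil4N/\varepsilon\rceil$, and suppose $J\le I$. Average over $i=1,\dots,J$. The last term telescopes, so

$$\frac12m(E)\le\frac N\varepsilon\,m(\Omega_J\setminus E)+\frac14m(E).$$

Thus

$$m(\Omega_J)\ge\Big(1+\frac\varepsilon{4N}\Big)m(E).$$

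The same argument applies with $\Omega_J,\Omega_{2J},\dots$ in place of $E$. Consequently

$$m(E)\le12\Big(1+\frac\varepsilon{4N}\Big)^{-\lfloor I/J\rfloor},$$

which is also trivially true when $I<J$. Since $A^{I+1}|E|>1$, this proves (5.1) and Theorem 1. ∎

## 6. Proof of Theorem 2

We follow the approximation scheme of [13, 15]. We use the following result for continuous coefficients, stated in the introduction of [15] and based on [8, Section 4.5]. Suppose a Lévy-type symbol is continuous in the state variable, is locally bounded, and tends to zero as $\xi\to0$ uniformly in the state variable. Then its martingale problem is solved by a conservative strong Markov family.

Extend $a$ to $t<0$ by a constant element of $\mathcal A$, and let $a^k$ be its mollifications in $(t,x)$. They take values in $\mathcal A$ by convexity. By Lebesgue differentiation, applied to a countable dense subset of $C(\Sigma)$, we have $a^k(z)\to a(z)$ weakly for almost every $z$.

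Treating time as an additional coordinate, the quoted result gives solutions $\mathbb P_k$ for $a^k$ with the prescribed initial law. By (2.2), a subsequence converges to a law $\mathbb P_\infty$. Estimate (K) holds for each $\mathbb P_k$ on every unit time interval. It passes to $\mathbb P_\infty$ for $f\in C_c$, and hence for Borel $f$.

Fix $\varphi\in C_c^\infty$. The functions $g_k(t,x)=L_{a^k(t,x)}\varphi(x)$ are continuous and uniformly bounded. They converge almost everywhere to $g(t,x)=L_{a(t,x)}\varphi(x)$. By (K) and (2.2),

$$\lim_{l\to\infty}\ \sup_{k\le\infty}\ \mathbb E_k\int_0^T|g_l-g|(t,X_t)\,dt=0.$$

In the martingale identities for $\mathbb P_k$, we may therefore replace $g_k$ by a fixed $g_l$, let $k\to\infty$, and then let $l\to\infty$. So $\mathbb P_\infty$ solves the martingale problem.

For the SDE, take a large constant $K$ and use the Lévy process $K(Z_t,t)$ with the matrix $K^{-1}(\sigma,b)$. If $\alpha<1$, use $KZ$ and $K^{-1}\sigma$. Solutions of the martingale problem give weak solutions by Kurtz's equivalence theorem [17]. Conversely, every weak solution is admissible by Itô's formula. ∎

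## 7. The lower bound

In Sections 7 and 8, $\alpha<2$ and $\nu$ is symmetric.

**Lemma 8.** *Given $\rho,V,T>0$, there is $c>0$, depending only on these numbers and the structural data, such that*

$$\mathbb P\big(|X_t-X_0-tv|<\rho\ \text{ for all }t\le T\big)\ge c$$

*for every admissible $X$ and every $\mathcal F_0$-measurable $v$ with $|v|\le V$.*

*Proof.* Let $\nu_a$ be the Lévy measure of $L_a$, and let $|e|=1$. Ellipticity gives

$$\int\big(1-\cos(e\cdot y/r)\big)\nu_a(dy)\ge\lambda r^{-\alpha}-\Lambda.$$

Let $\eta\le1$ and $r\le1/R\le1$. By (2.1), the region $|y|>Rr$ contributes at most $CR^{-\alpha}r^{-\alpha}$. On the region $|e\cdot y|\le\eta r$, the integrand is at most $\min(\eta^2,|y|^2/r^2)$, so this region contributes at most $C\eta^{2-\alpha}r^{-\alpha}$. Fix $R$ large and $\eta$ small. By symmetry, for all small $r$,

$$\nu_a\big(|y|\le Rr,\ e\cdot y<-\eta r\big)\ge cr^{-\alpha}.\tag{7.1}$$

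Let $\phi(x)=(\rho^2-|x|^2)_+^4$. At $x=\rho e$ we have $L_a\phi(x)=\int\phi(x+y)\,\nu_a(dy)$. For a fixed small $r$, the jumps in (7.1) satisfy $|x+y|^2\le\rho^2-\rho\eta r$. Hence $L_a\phi\ge c>0$ on $\partial B_\rho$, uniformly in $a$.

Since $\phi\in C_c^3$, the functions $L_a\phi$ are uniformly Lipschitz. Thus $L_a\phi-V|\nabla\phi|\ge0$ in a fixed neighbourhood of $\partial B_\rho$. On the rest of $B_\rho$, $\phi$ is bounded below. So for some $K$,

$$L_a\phi-V|\nabla\phi|+K\phi\ge0\quad\text{in }B_\rho.$$

It follows that $e^{Kt}\phi(X_t-X_0-tv)$, stopped when its argument leaves $B_\rho$, is a submartingale. It vanishes at that exit, and $\phi\le\phi(0)$. The required probability is therefore at least $e^{-KT}$. ∎

**Proof of Theorem 3(a).** Put $\tau=\tau_{B_4}$ and $W=[1/2,4]\times B_2$, and now write

$$m(F)=\mathbb E\int_0^\tau1_F(t,X_t)\,dt.$$

We use grid $0$ from Section 5. Let $P\subset W$ be a box of generation $j\ge1$, with initial time $t_0$ and spatial centre $x_0$. Define

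$$H_P=\{\tau>t_0,\ |X_{t_0}-x_0|<h_j/4\}.$$

We record three facts. Each uses the conditioning and rescaling of Section 2.

*(i)* $\mathbb P(H_P)\ge c^{j+1}$.

Apply Lemma 8 successively to bring $X$ within $h_i/4$ of $x_0$ at time $t_0-\ell_i$, for $i=1,\dots,j$. Apply it once more to reach time $t_0$. All the tubes used lie in $B_4$.

*(ii)* There is a structural $\delta\in(0,1)$ such that $|P\setminus F|\le\delta|P|$ implies

$$m(F\cap P)\ge c\,\ell_j\,\mathbb P(H_P).$$

Given $H_P$, Lemma 8 keeps $(t,X_t)$ in $P$ throughout the time interval of $P$ with probability at least $c$. By Theorem 1, the conditional expected time spent in $P\setminus F$ is at most $C\delta^\vartheta\ell_j$, for a structural $\vartheta>0$. Now take $\delta$ small. We call such a box *dense for $F$*.

*(iii)* Fix an integer $N_1$ with $\frac{N_1}{N_1+2}\cdot\frac1{1-\delta}\ge1+\frac\delta2$. If $\hat P=[\hat t,\hat t+\hat\ell)\times\hat I$ is the parent of $P$, put

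$$P^-=\big(\hat t-(N_1+1)\hat\ell,\ \hat t-\hat\ell\big)\times\hat I.$$

If $P^-\subset W$, then $m(P^-)\le C\ell_j\,\mathbb P(H_P)$.

Indeed, for every $s$ in the time interval of $P^-$, Lemma 8 gives $\mathbb P(H_P)\ge c\,\mathbb P(\tau>s,\ X_s\in\hat I)$. Integrate in $s$.

Fix a generation $j_0$, and suppose that no box of generation $j_0$ is dense for a Borel set $F$. Let $\mathcal P$ be the family of maximal dense boxes among the generations greater than $j_0$. These boxes are disjoint and cover almost all of $F$. Their parents are not dense. Considering the maximal parents, which are disjoint, we find

$$|F|\le(1-\delta)\Big|\bigcup_{\mathcal P}\hat P\Big|.$$

Put $F'=\bigcup_{\mathcal P}P^-$. For fixed $x$, extend each component $(t_1,t_2)$ of the time section of $F'$ to the right by $2(t_2-t_1)/N_1$. The extended intervals cover the time section of $\bigcup\hat P$. Hence $|\bigcup\hat P|\le(1+2/N_1)|F'|$. Together with (ii) and (iii), this gives

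$$|F'|\ge(1+\delta/2)|F|,\qquad m(F')\le C\,m(F),\tag{7.2}$$

provided the sets involved lie in $W$. They all lie within Euclidean distance $C2^{-j_0}$ of $F$.

Assume $|\Gamma|>0$. Let $K$ be the least integer with $(1+\delta/2)^K|\Gamma|>|W|$. Put $j_0=K+j_*$, where $j_*$ is structural and so large that $C(K+1)2^{-j_0}\le1/2$ for every $K$.

Iterate $F\mapsto F'$, starting from $\Gamma$. During the first $K$ steps, all the sets involved stay in $W$. By (7.2), the iteration cannot be performed $K$ times. So after fewer than $K$ steps we reach a set with a dense box of generation $j_0$. By (i), (ii) and (7.2),

$$m(\Gamma)\ge C^{-K}c^{j_0+2}4^{-j_0}.$$

Since $K\le1+C\log(|W|/|\Gamma|)$, this is the asserted bound. ∎

## 8. Regularity and the ABP estimate

**Lemma 9.** *Let $u:[0,1]\times\mathbb R^d\to[-1,1]$ be Borel, and let $O\supset B_1$ be open. Suppose that for every $(s,x)\in[0,1]\times B_1$, every $v\in\{u,-u\}$ and every $\epsilon>0$, there is an admissible $X$ with $X_0=x$ such that*

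$$v(s,x)\ge\mathbb E\,v\big(s+t\wedge\tau_O,X_{t\wedge\tau_O}\big)-t^{1/p}-\epsilon\qquad(0\le t\le1-s).$$

*Then $|u(0,x)-u(0,0)|\le C|x|^\beta$, with structural $C,\beta>0$.*

*Proof.* Let $R\ge\max(4,3^{1/\alpha})$. For $k\ge0$ let $\mathcal C_k=[0,R^{-k\alpha}]\times B_{R^{-k}}$ and $\omega_k=\operatorname{osc}_{\mathcal C_k}u$. Set $\omega_{-1}=2$.

Fix $k$ and put $r=R^{-k-1}$. Choose a sign and add a constant so that $v=\pm u+\text{const}$ satisfies $0\le v\le\omega_k$ on $\mathcal C_k$, and $v\ge\omega_k/2$ on at least half of $[2r^\alpha,3r^\alpha]\times B_r$.

For $(s,x)\in\mathcal C_{k+1}$, average the hypothesis over $t\in[2r^\alpha-s,3r^\alpha-s]$. By Theorem 3(a), rescaled, the positive part of $v$ contributes at least $c\omega_k$.

For $1\le l\le k+1$, (2.2) shows that $X$ leaves $B_{R^lr}$ by time $3r^\alpha$ with probability at most $CR^{-\alpha l}$. At the times in question, $v\ge-\omega_{k-l}$ on $B_{R^{l+1}r}$ for $l\le k$, and $v\ge-\omega_{-1}$ everywhere. Letting $\epsilon\to0$, we obtain

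$$\omega_{k+1}\le(1-c)\,\omega_k+C\sum_{l=1}^{k+1}R^{-\alpha l}\omega_{k-l}+3R^{-\alpha(k+1)/p}.$$

Here $c\in(0,1)$ and $C$ do not depend on $R$. For a large structural $R$, induction gives $\omega_k\le2(1-c/2)^k$. ∎

**Proof of Theorem 3(b).** Mollify $a$ in $x$. Let $(\mathbb P_k^x)$ be strong Markov solutions for the mollified coefficients, as in Section 6, with semigroups $P_t^k$. For $|g|\le1$, Lemma 9 applies to $u(s,x)=P_{1-s}^kg(x)$ with $O=\mathbb R^d$. By translation and rescaling, $P_t^k$ satisfies the asserted Hölder bound uniformly in $k$.

Choose a subsequence along which $\mathbb P_k^x$ converges for every rational $x$. For $0<t_1<\dots<t_l$ and $g_i\in C_b$, the functions

$$x\mapsto\mathbb E_k^x\prod_ig_i(X_{t_i})$$

are equicontinuous, by the Markov property and the Hölder bound. With (2.2), this shows that $\mathbb P_k^x$ converges to some $\mathbb P^x$ for every $x$. It also shows that $P_t^kg\to P_tg:=\mathbb E^{\,\cdot}g(X_t)$ locally uniformly for $g\in C_b$.

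The Markov property and the Hölder bound therefore pass to the limit. The bound for $g\in C_b$ is a total variation bound, so it extends to Borel $g$. By Section 6, $\mathbb P^x$ solves the martingale problem. The family is strong Markov because its paths are right-continuous and $P_tC_b\subset C_b$. ∎

The next lemma connects viscosity solutions with admissible processes.

**Lemma 10.** *Let $u\in C_b$ satisfy $\mathcal M^+u\ge-f$ in $O$, with $f$ continuous. Let $O'\Subset O$ be open, $x_0\in O'$ and $T,\epsilon>0$. There is an admissible $X$ with $X_0=x_0$ such that, with $\tau=\tau_{O'}$,*

$$u(x_0)\le\mathbb E\,u(X_{t\wedge\tau})+\mathbb E\int_0^{t\wedge\tau}f(X_s)\,ds+\epsilon\qquad(0\le t\le T).$$

*Proof.* Let $w(x)=\sup_y\{u(y)-|x-y|^2/\varrho\}$. This function is bounded, Lipschitz and semiconvex. It decreases to $u$ locally uniformly as $\varrho\downarrow0$. Fix $\epsilon'>0$.

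If $w-\varphi$ has a maximum at $x$, and $x^*$ attains the supremum defining $w(x)$, then $u-\varphi(\cdot+x-x^*)$ has a maximum at $x^*$. Also $|x-x^*|^2\le2\varrho\|u\|_\infty$. So for small $\varrho$,

$$\mathcal M^+w\ge-f-\epsilon'\quad\text{in }O'$$

in the viscosity sense. By (2.2), we can also ensure that $\mathbb E(w-u)(X_{t\wedge\tau})\le\epsilon'$ for all $t\le T$ and all admissible $X$ started at $x_0$.

By Aleksandrov's theorem, almost every $x$ satisfies

$$|w(x+y)-w(x)-\nabla w(x)\cdot y|\le C_x|y|^2\quad\text{for all }y.\tag{8.1}$$

At such a point $L_aw(x)$ is defined classically, and it is continuous in $a$.

Glue the upper paraboloid in (8.1) to a smooth function between $w$ and $w+r^2$, using a cutoff at scale $r$. This gives $\varphi_r\in C_b^2$ with

$$0\le(\varphi_r-w)(x+y)\le C_x'\min(|y|^2,r^2).$$

By (2.1), $|L_a\varphi_r(x)-L_aw(x)|\le CC_x'r^{2-\alpha}$ uniformly in $a$. So the inequality for $\mathcal M^+w$ holds classically at almost every point of $O'$. Selecting from a countable dense subset of $\mathcal A$, we obtain a Borel map $a:\mathbb R^d\to\mathcal A$ with

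$$L_{a(x)}w(x)\ge-f(x)-2\epsilon'\quad\text{for almost every }x\in O'.$$

Let $X$ be a solution for this coefficient started at $x_0$, given by Theorem 2. Let $w_k$ be standard mollifications of $w$. They are uniformly bounded, Lipschitz and semiconvex, so $L_aw_k$ is bounded below uniformly in $a$ and $k$.

At a point satisfying (8.1), the symmetric second differences of $w_k$ are $O(|y|^2\wedge1)$ uniformly in $k$, and $\nabla w_k(x)\to\nabla w(x)$. Hence $L_{a(x)}w_k(x)\to L_{a(x)}w(x)$ almost everywhere. By Theorem 1, $X$ spends no time in null sets. Dynkin's formula and Fatou's lemma now give

$$\mathbb E\,w(X_{t\wedge\tau})-w(x_0)\ge-\mathbb E\int_0^{t\wedge\tau}\big(f(X_s)+2\epsilon'\big)\,ds.$$

Take $\epsilon'=\epsilon/(2T+1)$. ∎

**Proof of Theorem 4.**

*(a)* Apply Lemma 8 on successive unit time intervals, with $\rho=1$ and $|v|=\operatorname{diam}O+1$. It gives $\mathbb P(\tau_O>l)\le(1-c)^l$ for every admissible process and every integer $l\ge0$. Applying Theorem 1 conditionally on $\{\tau_O>l\}$ and summing over $l$, we get

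$$\mathbb E\int_0^{\tau_O}f(X_s)\,ds\le C\|f\|_{L^p(O)}.$$

The set $O'=\{u>\epsilon\}$ is compactly contained in $O$. For $x_0\in O'$, Lemma 10 with $t=T=l$ gives

$$u(x_0)\le2\epsilon+(1-c)^l\|u\|_\infty+C\|f\|_{L^p(O)}.$$

Let $l\to\infty$ and $\epsilon\to0$.

*(b)* Apply Lemma 10 to $-u$, with $O'=B_4$, $T=3$ and $x_0\in B_1$. By Theorem 1,

$$\mathbb E\,u(X_{t\wedge\tau})\le u(x_0)+C\|f\|_{L^p(B_5)}+\epsilon\qquad(t\le3).$$

Integrate over $t\in[1,3]$, and use Theorem 3(a) with $\Gamma=[1,3]\times(\{u>s\}\cap B_1)$. Letting $\epsilon\to0$ gives, for all $s>0$,

$$s\,|\{u>s\}\cap B_1|^{N_0}\le C\big(u(x_0)+\|f\|_{L^p(B_5)}\big).$$

This proves (b) with $\epsilon_0=1/(2N_0)$.

*(c)* For $t\le1$, Theorem 1 gives

$$\mathbb E\int_0^{t\wedge\tau_{B_4}}f(X_s)\,ds\le Ct^{1/p}\|f\|_{L^p(B_5)}.$$

Normalize so that $\|u\|_\infty+C\|f\|_{L^p(B_5)}\le1$. Lemma 10, applied to $u$ and $-u$ with $O'=B_4$, verifies the hypothesis of Lemma 9 around each point of $B_1$. ∎

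## 9. Proof of Theorem 5

For $j\ge1$, choose a smooth $1$-periodic function $g_j$ on $\mathbb R$ with mean zero, such that $g_j(s)=1$ whenever $\operatorname{dist}(s,\mathbb Z)\ge4^{-j}$. For a positive integer $N_j$, put

$$\varphi_j(x)=\sum_{k\ne0}\hat g_j(k)\,|2\pi kN_j|^{-\alpha_2}e^{2\pi ikN_jx_1}.$$

Then $(-\Delta)^{\alpha_2/2}\varphi_j(x)=g_j(N_jx_1)$. Since $\alpha_1<\alpha_2$, we can take $N_j$ so large that

$$\|\varphi_j\|_\infty+\|(-\Delta)^{\alpha_1/2}\varphi_j\|_\infty\le1/j.$$

Define the open set

$$A=\bigcup_{j\ge1}\{x:\operatorname{dist}(N_jx_1,\mathbb Z)<4^{-j}\}.$$

Its intersection with the unit cube has measure at most $\sum_j2\cdot4^{-j}=2/3$. So $A^c$ has positive measure.

Let $L$ be the operator with symbol $|\xi|^{\alpha(x)}$, and suppose that $X$ solves its martingale problem. We have $L\varphi_j=-1$ on $A^c$ and $|L\varphi_j|\le1/j$ on $A$. Dynkin's formula extends to $\varphi_j\in C_b^\infty$ by cutting off, and it gives

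$$\mathbb E\int_0^t1_{A^c}(X_s)\,ds\le\frac{2+t}{j}\qquad\text{for every }j.$$

Hence $X$ spends no time in $A^c$. It therefore solves the martingale problem for $-(-\Delta)^{\alpha_1/2}$, and so is the isotropic $\alpha_1$-stable process. That process has a strictly positive transition density, so it spends positive expected time in $A^c$. This is a contradiction. ∎
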